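\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2cm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\def\C{\mathbb{C}}
\def\D{\mathbb{D}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\M{\mathbf{M}}
\def\mm{\mathsf{m}}
\def\ve{\varepsilon}
\def\dd{\mathrm{d}}
\def\wt{\widetilde}
\def\diam{\mathrm{diam}}
\def\Leb{\mathrm{Leb}}
\def\Var{\mathrm{Var}}
\def\1{\mathbf{1}}

\title{Critical and supercritical Liouville quantum gravity\\ are determined by their metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every matter central charge below $25$, a Liouville quantum gravity surface is determined by its structure as an abstract metric space: isometries are conformal or anticonformal, and they identify the underlying fields. This is new in the critical and supercritical phases. In the critical phase we also prove that the volume measure, which is the critical Gaussian multiplicative chaos, is a constant multiple of the Hausdorff measure with gauge $r^d\log\log(1/r)$.
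\end{abstract}

\section{Introduction}

Liouville quantum gravity (LQG) is a family of random geometries built from a planar Gaussian free field $h$. For every $\xi>0$ there is a canonical metric $D_h$, whose length element is formally $e^{\xi h}|\dd z|$. It comes with an exponent $Q=Q(\xi)>0$, and its matter central charge is $25-6Q^2$. There are three phases, separated by the value $\xi_c$ at which $Q=2$. The subcritical metrics ($\xi<\xi_c$) were constructed by Ding, Dub\'edat, Dunlap and Falconet \cite{DDDF} and Gwynne and Miller \cite{GM}, and they include the metric of the Brownian sphere. The critical and supercritical metrics were constructed by Ding and Gwynne \cite{DG1,DG2}, see also Pfeffer \cite{Pfe}. The critical metric still induces the Euclidean topology \cite{DG3}. It is the limit of the subcritical metrics \cite{Kav}, and a recent preprint \cite{OAI} obtains it as the scaling limit of Fortuin--Kasteleyn maps with $q=4$. In the supercritical phase, a dense uncountable set of points lies at infinite distance from all others. The remaining points form a metric space of infinite Hausdorff dimension which is not locally compact.

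It is natural to ask whether the metric carries all the information. If one forgets how the surface sits in the plane, can its volume measure, its conformal structure and its field be recovered from distances alone? Le Gall \cite{LG} proved that the volume measure of the Brownian sphere is a multiple of the Hausdorff measure with gauge $r^4\log\log(1/r)$. Miller and Sheffield \cite{MS} had shown that the metric and the measure of the Brownian sphere determine its conformal structure. Gwynne, Miller and Sheffield \cite{GMS} made this reconstruction explicit, and Ang, Falconet and Sun \cite{AFS} extended it to all $\xi<\xi_c$. Finally Gwynne and Sung \cite{GS} recovered the subcritical measure as a Minkowski content, which settled the question for $\xi<\xi_c$. See also \cite{MT} for quasisymmetric rigidity of the Brownian sphere.

To our knowledge, no such result was available for $\xi\geq\xi_c$, and the above methods do not apply there. The volume estimates of \cite{AFS} come from summing $r^{Q^2/2-2}$ over dyadic scales $r$, which requires $Q>2$. The reconstruction in \cite{GMS,AFS} begins by sampling points from the volume measure, and a supercritical surface has no natural locally finite volume measure \cite{BGS}.

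Our first theorem answers the question in all phases. We let $X_h$ be the set of points of $\C$ at finite $D_h$-distance from some other point.

\begin{theorem}\label{rigid}
For every $\xi>0$ there is a set $\mathcal G_\xi$ of distributions, of full measure for the whole-plane Gaussian free field, with the following property. Let $h\in\mathcal G_\xi$ and $\wt h\in\mathcal G_{\wt\xi}$, and let $D$ and $\wt D$ be their LQG metrics with parameters $\xi$ and $\wt\xi$.
\begin{itemize}
\item[\rm(i)] Let $f:U\to\wt U$ be a homeomorphism between two domains of $\C$, and assume that the $\wt D$-length of $f\circ P$ equals the $D$-length of $P$ for every path $P$ in $U$. Then $\xi=\wt\xi$, the map $f$ is conformal or anticonformal, and
\begin{equation}\label{coord}
h=\wt h\circ f+Q\log|f'|\quad\hbox{on }U.
\end{equation}
\item[\rm(ii)] If $f$ is an isometry from $(X_h,D)$ onto $(X_{\wt h},\wt D)$, then $\xi=\wt\xi$, the map $f$ is the restriction of a M\"obius transformation or of its conjugate, and \eqref{coord} holds away from the pole of $f$.
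\end{itemize}
\end{theorem}

Thus the isometry class of $(X_h,D_h)$ determines the central charge, the conformal structure up to orientation, and the field. Nothing is assumed about the joint law of $h$ and $\wt h$. Note that supercritical metrics with different values of $\xi$ cannot be told apart by their dimensions.

At $\xi=\xi_c$ there is a volume measure $\mu$, namely the critical Gaussian multiplicative chaos \cite{DRSV1,DRSV2}. Our second theorem expresses it in terms of distances. We write $m^\varphi$ for the Hausdorff measure of $(\C,D_h)$ with gauge $\varphi$.

\begin{theorem}\label{haus}
Let $\xi=\xi_c$, $d=2/\xi_c$, and $\varphi(r)=r^d\log\log(1/r)$ for small $r$. There is a deterministic $\kappa\in(0,\infty)$ such that, almost surely, $m^\varphi(A)=\kappa\,\mu(A)$ for all Borel sets $A\subset\C$.
\end{theorem}

The Euclidean construction of $\mu$ needs an extra logarithmic normalization, which is the signature of criticality. Theorem \ref{haus} shows that this logarithm is absent from the intrinsic description: the gauge has the same form as for the Brownian sphere.

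We now describe the proofs. For Theorem \ref{rigid}, we first show by a length--area argument that $f$ is quasiconformal. Comparing sums of squared diameters with areas is a classical idea, found in \cite{Can} and, for LQG, in \cite{GMS}. Coverings by metric balls of a fixed radius are not suitable in the supercritical phase, where they are not locally finite. Instead we match each dyadic square of the first surface with a dyadic square of the second one having a related quantum size. After averaging over many scales, this matching has bounded weighted multiplicity. We then zoom in at a typical point, where the ergodic theorem forces the differential of $f$ to be a similarity and also yields \eqref{coord}.

The proof of Theorem \ref{haus} follows the plan of \cite{LG}: factorial moment bounds for volumes of balls, a supply of unusually heavy balls, and a zero-one law. Each step needs a substitute for the Brownian snake. For the moments, we group points into clusters as in \cite{AFS}. At criticality we cannot lose any exponential factor along the annuli separating clusters. We therefore treat the radial part of the field in these annuli exactly, and decouple the rest by a Brascamp--Lieb inequality. Heavy balls are produced by lowering the field along a hierarchical grid.

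Section \ref{sec:pre} lists the results we use. Sections \ref{sec:qc} and \ref{sec:rigid} prove Theorem \ref{rigid}. Sections \ref{sec:mom} and \ref{sec:up} compare $m^\varphi$ with $\mu$ in both directions, and Section \ref{sec:01} completes the proof of Theorem \ref{haus}.

\section{Preliminaries}\label{sec:pre}

We write $\D(z,r)$ for open Euclidean discs, $\diam$ for Euclidean diameters, and $B(x,\ve)$ for closed balls of the LQG metric. The constants $c,C\in(0,\infty)$ may change from line to line.

\subsection{The field and the metric}

Let $h$ be a whole-plane Gaussian free field (GFF), with covariance $\log(1/|z-w|)$ modulo constants. Its average on $\partial\D(z,r)$ is denoted by $h_r(z)$, and we normalize by $h_1(0)=0$. The process $t\mapsto h_{e^{-t}}(z)-h_1(z)$ is a standard Brownian motion, independent of the \emph{lateral part} $h-h_{|\cdot-z|}(z)$ of $h$ around $z$. Modulo constants, the law of $h$ is invariant under similarities, and the dilations about a point act as a mixing flow.

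For every $\xi>0$, the metric $D=D_h$ has the following properties, see \cite{DG2,Pfe}.
\begin{itemize}
\item[(M1)] $D$ is a lower semicontinuous length metric on $\C$ with values in $[0,\infty]$. The lengths of paths in a fixed open set are determined by the restriction of $h$ to that set.
\item[(M2)] Adding a continuous function $g$ to $h$ multiplies the length element by $e^{\xi g}$. For fixed $a\in\C\setminus\{0\}$ and $b\in\C$, a.s.\ $D_h(a\cdot+b,a\cdot+b)=D_{h(a\cdot+b)+Q\log|a|}$.
\item[(M3)] If $K_1,K_2$ are disjoint nondegenerate continua in a domain $U$, the infimal length of a path in $U$ from $K_1$ to $K_2$ has finite moments of all positive and negative orders.
\item[(M4)] $D$ is finite on $X_h\times X_h$, and the inclusion of $(X_h,D)$ in $\C$ is continuous. If $\xi=\xi_c$, then $X_h=\C$ and $D$ induces the Euclidean topology \cite{DG3}.
\end{itemize}
A \emph{circuit} of an open annulus is a closed path in it that separates the two boundary circles. Circuits can be assembled from finitely many crossings as in (M3), so their infimal length also has moments of all orders.

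\subsection{The critical measure}

Set $V_t(z)=2t-h_{e^{-t}}(z)$. We use the following facts, see \cite{DRSV1,DRSV2,HRV,Pow1} and the survey \cite{Pow2}.
\begin{itemize}
\item[(C1)] As $u\to\infty$, the measures $\mu_u(\dd z)=\sqrt u\,e^{2u-2V_u(z)}\dd z$ converge vaguely in probability to a nonatomic Radon measure $\mu$ with full support.
\item[(C2)] The measure $\mu$ is locally determined by $h$. It is multiplied by $e^{2g}$ when a continuous function $g$ is added to $h$, and it obeys the coordinate change rule of (M2) with $Q=2$.
\item[(C3)] For every bounded set $U$, a.s.\ $\inf\{V_t(z):z\in U,\ t\geq0\}>-\infty$.
\end{itemize}

\subsection{A decoupling inequality}

The next lemma is a variant of the checkerboard estimate of \cite{GRS}.

\begin{lemma}\label{BL}
Let $A_1,\ldots,A_k$ be disjoint round annuli, each with ratio of radii at least $e$. Let $F_i$ be a function of the restriction of $h$ to $A_i$ modulo constants. If all $F_i$ are nonnegative, then $\E[\prod F_i]\leq\prod\E[F_i^4]^{1/4}$. If all $F_i$ are linear, then $\Var(\sum F_i)\leq4\sum\Var(F_i)$.
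\end{lemma}

\begin{proof}
In the Cameron--Martin space, let $\Pi_i$ be the projection onto the orthogonal complement of the functions that are constant on $A_i$. Given $g$, extend $g|_{A_i}$ harmonically to both components of the complement of $A_i$. By Fourier expansion, each of the two extensions has Dirichlet energy at most $\coth(1)$ times the energy of $g$ in $A_i$. The extended function has the same projection as $g$. Since $1+2\coth(1)<4$, we get $\sum\Pi_i\leq4\,\mathrm{Id}$, which is equivalent to the variance bound. The variance bound implies the first assertion by the Gaussian Brascamp--Lieb inequality \cite[Theorem 1]{CDP} and finite-dimensional approximation.
\end{proof}

\subsection{Hausdorff measures}

Since $\varphi$ is regularly varying, multiplying the metric by $\lambda$ multiplies $m^\varphi$ by $\lambda^d$. We use the Rogers--Taylor density theorems in the form given in \cite[Section 2.5]{LG}, where measurability is also discussed.

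\begin{lemma}\label{dens}
Let $\nu$ be a finite Borel measure on a compact metric space and let $b>0$. If $\limsup_{\ve\to0}\nu(B(x,\ve))/\varphi(\ve)\leq b$ at every point of a Borel set $A$, then $m^\varphi(A)\geq c\,\nu(A)/b$. If this limsup is at least $b$ at every point of $A$, then $m^\varphi(A)\leq C\nu(A)/b$. The constants depend only on $\varphi$.
\end{lemma}

\section{A distortion estimate}\label{sec:qc}

In this section and the next, $\xi>0$ is arbitrary. The set $\mathcal G_\xi$ consists of the fields that satisfy the pathwise statements in (M1) and (M4), the conclusions of Lemmas \ref{lln} and \ref{erg} below, and the property that every annulus with rational center and radii has a circuit of finite length. Our aim here is the following result.

\begin{proposition}\label{qc}
Under the assumptions of Theorem \ref{rigid}(i), $f$ or its conjugate is quasiconformal.
\end{proposition}

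Consider a system of dyadic squares with all side lengths $2^{-n}$, $n\in\Z$. A square $S$ has center $z_S$, side $r_S$ and parent $S^+$, and we set $S^*=\D(z_S,8r_S)$. All circles in the next two definitions are centered at $z_S$.
\begin{itemize}
\item Consider unions of a circuit of the annulus with radii $r_S,2r_S$ and of a path in $\D(z_S,6r_S)$ joining the circles of radii $r_S$ and $5r_S$. Let $\ell_S$ be twice their infimal total length, and let $\Gamma_S$ be such a union of total length at most $\ell_S$.
\item Let $w_S$ be the distance between the circles of radii $6r_S$ and $7r_S$.
\end{itemize}
The set $\Gamma_S$ is connected, surrounds $S$, and meets $\Gamma_{S^+}$. By (M2) and (M3), the ratios of $\ell_S$ and $w_S$ to $r_S^{\xi Q}e^{\xi h_{r_S}(z_S)}$ have laws independent of $S$, with moments of all orders.

Let $p_S$ be the least integer $p\geq4$ such that $\ell_T\leq2^{p/2}w_T$ for every square $T$ of side $2^{-p}r_S$ meeting $S^*$. Define
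\begin{align*}
K_S&=2+16\,\ell_S/w_S,\\
M_S&=\#\{T:r_T\geq r_S,\ T^*\cap S^*\neq\emptyset,\ w_T\leq2w_S\},\\
R_T&=1\vee\sup\{2^{p_S}:r_T=2^{-p_S}r_S,\ T\cap S^*\neq\emptyset\}.
\end{align*}
Let $R_{T,j}$ be the maximum of $R$ over the $4^j$ subsquares of $T$ of side $2^{-j}r_T$, and put
$$G_T(k)=\sum_{j\geq0}4^{-j}R_{T,j}^2\,\1_{\{\ell_T\leq2^{-j-k}<2\ell_{T^+}\}},\qquad
G_T=\Big(2+\log_2^+\frac{\ell_{T^+}}{\ell_T}\Big)\sum_{j\geq0}4^{-j}R_{T,j}^2 .$$
Then $\sum_{k\in\Z}G_T(k)\leq G_T$.

\begin{lemma}\label{lln}
The dyadic system can be chosen so that the following holds a.s., with a deterministic $C$. Let $Z_S=K_S^2M_S^2+G_S$. For every bounded open set $W$,
\begin{equation}\label{lln1}
\limsup_{N\to\infty}\frac1N\sum_{S\subset W,\ 2^{-N}\leq r_S\leq1}r_S^2Z_S\leq C\,\Leb(W),
\end{equation}
and $Z_S\leq1/r_S$ for all sufficiently small squares $S\subset W$.
\end{lemma}

\begin{proof}
We first check that $Z_S$ has moments of all positive orders, uniformly in $S$ and in the system. This is clear for $K_S$. Boundedly many squares $T$ of side $2^jr_S$ satisfy $T^*\cap S^*\neq\emptyset$. For each of them, $\log(w_T/w_S)$ is the sum of $j\xi Q\log2$, of a centered Gaussian variable with variance $O(1+j)$, and of two terms with exponential tails. As $Q>0$, we get $\P(w_T\leq2w_S)\leq Ce^{-cj}$, which handles $M_S$. By a union bound, $\P(p_S>p)$ decays faster than any exponential, so $R_T$ has all moments. Hence $\|R_{T,j}^2\|_q\leq C_q4^{j/q}$ for all $q\geq2$, which handles $G_T$. The last assertion now follows from the Borel--Cantelli lemma.

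Choose the system at random, independently of $h$: the squares of side $1$ are uniformly shifted, and each coarser generation is chosen uniformly among the four possibilities. The law of the system is invariant under translations, and dilation by $2$ about a point acts on it as a Bernoulli shift. Let $S_n(z)$ be the square of side $2^{-n}$ containing $z$. Since $Z_S$ is unchanged when a constant is added to $h$, the sequence $(Z_{S_n(z)})_n$ is stationary and ergodic, with a law independent of $z$. Its averages converge a.s.\ to a constant, and their supremum is square integrable by the maximal inequality. By Fubini's theorem and dominated convergence, the averages converge a.s.\ in $L^1_{\rm loc}(\dd z)$, which gives \eqref{lln1}. Almost every system therefore has the required property.
\end{proof}

The next lemma associates a square with an arbitrary path.

\begin{lemma}\label{match}
Let $k\in\Z$ and $\ve=2^{-k}$. Let $P$ be a nonconstant path of $D$-length at most $\ve$, whose closed $2\ve$-neighborhood for $D$ is a bounded subset of $\C$. Then this neighborhood contains $\Gamma_T$ for some square $T$ such that
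$$\diam(P)^2\leq2^{10}\,r_T^2\,G_T(k).$$
\end{lemma}

\begin{proof}
Choose $S$ containing $P(0)$ with $16r_S\leq\diam(P)<32r_S$, and set $p=p_S$ and $\rho=2^{-p}r_S$. The path meets every circle centered at $z_S$ with radius $r_S+20i\rho\leq7r_S$, $i\geq0$. It therefore visits at least $0.3\cdot2^p\geq2^{p/2}$ squares $T$ of side $\rho$ that meet $S^*$ and whose discs $\D(z_T,7\rho)$ are disjoint. The sum of their $w_T$ is at most $\ve$. One of them, say $T_0$, thus has $\ell_{T_0}\leq2^{p/2}w_{T_0}\leq\ve$, and $P$ meets $\Gamma_{T_0}$.

Let $T_j$ be the $j$-th ancestor of $T_0$, and let $j$ be the first index such that $\ell_{T_{j+1}}>2^{-j-1}\ve$. The sets $\Gamma_{T_0},\ldots,\Gamma_{T_j}$ have a connected union of total length at most $2\ve$. In particular $j$ is finite, by the boundedness assumption. The square $T=T_j$ satisfies $\ell_T\leq2^{-j}\ve<2\ell_{T^+}$ and $\diam(P)\leq32\cdot2^p\,2^{-j}r_T\leq32\,R_{T,j}2^{-j}r_T$.
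\end{proof}

\begin{proof}[Proof of Proposition \ref{qc}]
Quantities attached to $\wt h$ carry a tilde. Fix a compact set $K\subset U$ and bounded open sets $W\supset K$ and $\wt W\supset f(K)$. For large $N$, let $\mathcal S_N$ be the set of squares $S$ that meet $K$ and satisfy $2^{-2N}\leq r_S<2^{-N}$ and $\diam f(S)>r_S^2$. For these squares, $S^*\subset W\cap U$ and $f(S^*)\subset\wt W$.

Given $S\in\mathcal S_N$, define $k_S$ by $2^{-k_S}\leq w_S/8<2^{1-k_S}$. The connected set $f(\Gamma_S)$ surrounds $f(S)$, and it is a union of at most $K_S$ paths of $\wt D$-length at most $2^{-k_S}$. One of these paths has diameter at least $\diam f(S)/K_S$. Any path from $f(\Gamma_S)$ to the complement of $f(S^*)$ has length at least $w_S$. Lemma \ref{match} thus provides a square $T=T(S)$ of the second system with
\begin{equation}\label{qc1}
\wt\Gamma_T\subset f(S^*),\qquad (\diam f(S))^2\leq2^{10}K_S^2\,r_T^2\,\wt G_T(k_S).
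\end{equation}
In particular $T\subset f(S^*)$. The last assertion of Lemma \ref{lln} gives $r_S^4\leq2^{10}r_S^{-2}r_T$, so that $r_T\geq2^{-13N}$ when $N$ is large.

Fix $T$ and $k$, and list the squares $S$ with $T(S)=T$ and $k_S=k$ by nonincreasing size. Their discs $S^*$ have a common point, and their values of $w_S$ differ by a factor at most $2$. The $i$-th square in the list therefore has $M_S\geq i$, and the sum of $M_S^{-2}$ over the list is at most $2$. Summing \eqref{qc1}, we get
$$\sum_{S\in\mathcal S_N}\frac{(\diam f(S))^2}{K_S^2M_S^2}\leq2^{11}\sum_{T\subset\wt W,\ 2^{-13N}\leq r_T\leq1}r_T^2\,\wt G_T .$$
Apply the Cauchy--Schwarz inequality, and use \eqref{lln1} for both fields. The squares of side $2^{-n}$ with $\diam f(S)\leq r_S^2$ contribute only $O(2^{-n})$ to the inner sum below. Hence
$$\limsup_{N\to\infty}\frac1N\sum_{n=N+1}^{2N}\ \sum_{r_S=2^{-n},\ S\cap K\neq\emptyset}r_S\,\diam f(S)\leq C\sqrt{\Leb(W)\,\Leb(\wt W)}.$$

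Let $f_n$ equal $f(z_S)$ on each square $S$ of side $2^{-n}$. Its total variation in the interior of $K$ is at most four times the inner sum, and $f_n\to f$ locally uniformly. By lower semicontinuity, $f$ has locally bounded variation. Shrinking $W$ and $\wt W$, and then approximating a compact set by compact neighborhoods, we obtain
$$|\nabla f|(K)\leq C\sqrt{\Leb(K)\,\Leb(f(K))}\qquad\hbox{for every compact }K\subset U.$$
The measure $|\nabla f|$ is therefore absolutely continuous, so $f\in W^{1,1}_{\rm loc}$. By the Gehring--Lehto theorem, $f$ is differentiable a.e. Applying the last bound to small discs gives $|\nabla f|^2\leq C|\det\nabla f|$ a.e., which is the analytic definition of quasiconformality \cite{AIM}.
\end{proof}

\section{Proof of the rigidity theorem}\label{sec:rigid}

Let $\mathcal C$ be the family of compact convex neighborhoods $\Omega$ of $0$. Set
$$Y(z,\Omega,t)=\log D(z,z+e^{-t}\partial\Omega)-\xi\big(h_{e^{-t}}(z)-Qt\big),\qquad \Lambda(\Omega)=\E[Y(0,\Omega,0)].$$
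Let us check that $\log D(0,K)$ is square integrable for every nondegenerate continuum $K$ not containing $0$. Its negative part is controlled by (M3). By chaining the sets $\Gamma_S$ and using lower semicontinuity, $D(0,K)$ is at most a variable as in (M3) plus the sum of $\ell_S$ over the small squares containing $0$. This sum has a finite moment of small order $\theta>0$, because $\E[\ell_S^\theta]\leq Cr_S^{\theta\xi Q-\theta^2\xi^2}$.

The function $\Lambda$ is increasing and rotation invariant, and $\Lambda(a\Omega)=\Lambda(\Omega)+\xi Q\log a$ for $a>0$. Write $\lambda(a,b)=\Lambda([-a,a]\times[-b,b])$. For $b\geq1$, $\lambda(1,b)$ lies between $\lambda(1,1)$ and $\E\log D(0,\{1\}\times[-1,1])$. Hence
\begin{equation}\label{rect}
\lambda(a,b)=\xi Q\log(a\wedge b)+O(1),\qquad\hbox{uniformly in }a,b>0.
\end{equation}

\begin{lemma}\label{erg}
Almost surely, for a.e.\ $z$ and every $\Omega\in\mathcal C$, as the integer $n$ tends to infinity,
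$$\frac1n\int_0^nY(z,\Omega,t)\,\dd t\to\Lambda(\Omega),\qquad Y(z,\Omega,n)=o(\sqrt n),\qquad\limsup\frac{h_{e^{-n}}(z)}{\sqrt{2n\log\log n}}=1.$$
For each $\Omega$, the averages in the first limit are dominated by a locally integrable function of $z$.
\end{lemma}

\begin{proof}
For fixed $z$ and $\Omega$, the process $Y(z,\Omega,\cdot)$ is stationary, ergodic and square integrable, with a law independent of $z$. Apply the ergodic theorem and its maximal inequality, the Borel--Cantelli lemma, the law of the iterated logarithm, and Fubini's theorem. This proves the assertions for a countable dense subfamily of $\mathcal C$. They extend to $\mathcal C$ because $Y$ is increasing in $\Omega$ and $\Lambda$ is continuous.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}(i)]
By Proposition \ref{qc}, $f$ and $f^{-1}$ preserve null sets, and $f$ has an invertible differential a.e.\ \cite{AIM}. So we may fix a point $z$, outside a null set, where $L=\nabla f(z)$ is invertible and where Lemma \ref{erg} applies both to $(h,z)$ and to $(\wt h,f(z))$. Put
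$$\Delta_t(z)=\xi\big(h_{e^{-t}}(z)-Qt\big)-\wt\xi\big(\wt h_{e^{-t}}(f(z))-\wt Qt\big).$$
For $\delta\in(0,1)$ and large $t$, the set $f(z+e^{-t}\Omega)$ lies between the two sets $f(z)+(1\pm\delta)e^{-t}L\Omega$. Since $f$ preserves lengths,
\begin{equation}\label{sandwich}
\wt Y(f(z),(1-\delta)L\Omega,t)\leq Y(z,\Omega,t)+\Delta_t(z)\leq\wt Y(f(z),(1+\delta)L\Omega,t).
\end{equation}
It follows first that $\Delta_n(z)=o(\sqrt n)$. This forces $\xi Q=\wt\xi\wt Q$, and then $\xi=\wt\xi$ by the law of the iterated logarithm. Next, averaging \eqref{sandwich} and letting $\delta\to0$, we get
\begin{equation}\label{kappa}
\lim_{n\to\infty}\frac1n\int_0^n\Delta_t(z)\,\dd t=\Lambda(L\Omega)-\Lambda(\Omega)\qquad\hbox{for every }\Omega\in\mathcal C.
\end{equation}

The left-hand side, which we call $\chi$, does not depend on $\Omega$. Let $\sigma_1\geq\sigma_2$ be the singular values of $L$, and take for $\Omega$ a rectangle whose sides are parallel to the singular directions. We find $\lambda(\sigma_1a,\sigma_2b)=\lambda(a,b)+\chi$ for all $a,b>0$, and thus
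$$\lambda(\sigma_1^j,\sigma_2^j)=\lambda(1,1)+j\chi\qquad(j\in\Z).$$
By \eqref{rect}, letting $j\to+\infty$ gives $\chi=\xi Q\log\sigma_2$, and letting $j\to-\infty$ gives $\chi=\xi Q\log\sigma_1$. Hence $\sigma_1=\sigma_2$ a.e. A quasiconformal map with this property is conformal.

Let $\bar h_n=n^{-1}\int_0^nh_{e^{-t}}\,\dd t$, and define $\bar k_n$ from $\wt h$ in the same way. Then \eqref{kappa} says that $\bar h_n-\bar k_n\circ f\to Q\log|f'|$ a.e. As $f$ is now smooth, a bound of the form \eqref{sandwich}, with three fixed discs in place of the convex sets, holds for large $t$ locally uniformly in $z$. By the domination in Lemma \ref{erg}, the convergence holds in $L^1_{\rm loc}(U)$. Since $\bar h_n\to h$ and $\bar k_n\to\wt h$ as distributions, \eqref{coord} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}(ii)]
Write $X=X_h$ and $\wt X=X_{\wt h}$. We show that $f$ extends to a homeomorphism of the Riemann sphere $\widehat\C$. The existence of finite circuits has two consequences.

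First, every nondegenerate continuum contains infinitely many points of $X$, because it crosses infinitely many disjoint rational annuli. In particular $X$ is dense. Second, if $W$ is a domain, any two points of $X\cap W$ are joined in $W$ by a path of finite length. Indeed, a nonconstant path of finite length starts from each of them, and these two paths can be linked by a chain of small intersecting circuits in $W$.

Let $J$ be a Jordan domain of $\widehat\C$ whose boundary is contained in a circuit of finite length. By (M4), $f(\partial J)$ is a Jordan curve. By the second remark, $X\cap J$ is one of the two path components of $(X\setminus\partial J,D)$. Hence $f(X\cap J)=\wt X\cap\wt J$, where $\wt J$ is one of the two Jordan domains bounded by $f(\partial J)$.

Given $z\in\widehat\C$, take a decreasing sequence of such domains $J_n$ containing $z$ and shrinking to $z$. The closures of the $\wt J_n$ decrease to a continuum that contains at most one point of $\wt X$. By the first remark, this continuum is a single point. So $f$ has a limit at every $z\in\widehat\C$, and it extends continuously. The same holds for $f^{-1}$, and the two extensions are inverse to each other by density.

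The extension maps $X$ onto $\wt X$, and nonconstant paths that leave these sets have infinite length. It therefore preserves all lengths, and part (i) applies on $\C\setminus\{f^{-1}(\infty)\}$. Isolated points are removable, which completes the proof.
\end{proof}

\section{Moments of the volume of critical balls}\label{sec:mom}

From now on $\xi=\xi_c$, so that $Q=2$ and $\xi d=2$. Fix an open disc $U$ of diameter at most $1/100$, and $\beta\geq1$. Constants may depend on $U$ and $\beta$. Consider the event
$$\mathcal A=\{|V_0(z)|\leq\beta\hbox{ and }V_t(z)-V_0(z)>-\beta\hbox{ for all }z\in U,\ t\geq0\}.$$
By (C3), $\P(\mathcal A)\to1$ as $\beta\to\infty$. Let $\M$ be the measure $\1_{\mathcal A}\1_U(x)\,\mu(\dd x)\,\P(\dd h)$ on pairs $(h,x)$. The lower bound for $m^\varphi$ rests on the following estimate.

\begin{proposition}\label{mom}
For every integer $n\geq2$ and every $L\geq1$,
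$$\M\Big[\mu\big(B(x,e^{-\xi L})\cap U\big)^{n-1}\Big]\leq C^n\,n!\,L^2\,e^{-2L(n-1)}.$$
\end{proposition}

We need a ballot estimate and a geometric lemma. For a continuous function $W$ on $[0,t]$ with $t\geq1$, put
$$\mm_t(W)=\min_{0\leq s\leq t-1}\ \max_{[s,s+1]}W.$$

\begin{lemma}\label{ballot}
Let $W$ be a standard Brownian motion started at $0$. For $t\geq3$ and $L\geq1$,
\begin{align*}
\E[e^{\theta\mm_t(W)}]&\leq Ct^{-1/2}\quad(1/2\leq\theta\leq2),\\
\E[e^{\theta\mm_t(W)-W_t}]&\leq Ct^{-3/2}\quad(3/2\leq\theta\leq3),\\
\E[e^{-W_t/L}\1_{\{\min_{[0,t]}W>-\beta\}}]&\leq CL^2t^{-3/2}.
\end{align*}
\end{lemma}

\begin{proof}
Let $\psi(x)=1+x$ for $x\geq0$ and $\psi(x)=e^{-x^2/2}$ for $x<0$. We claim that, when $W$ starts from $x$,
$$\P_x(\mm_t>0)\leq C\psi(x)\,t^{-1/2}\qquad(t\geq1).$$
For $x\geq0$, run successive trials. In each, wait until $W\leq-1$, then watch $W$ for one unit of time, and declare a success if it stays negative. Each trial succeeds with conditional probability at least $1/2$. The first trial lasts longer than $s$ with probability at most $C(1+x)s^{-1/2}$. For $i\geq2$, the $i$-th trial does so with probability at most $Cs^{-1/2}$, conditionally on the first $i-2$ trials. If $\mm_t>0$, then for some $i$ the first $i-1$ trials fail and the $i$-th lasts longer than $t/(2i^2)$. Summing over $i$ proves the claim for $x\geq0$. For $x<0$, the process must first reach $0$ before time $1$, and the claim follows from the strong Markov property.

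Split $[0,t]$ into three equal parts, bound the transition density on the middle part, and reverse time on the last one. This gives $\P_x(\mm_t>0,\,W_t\in\dd y)\leq C\psi(x)\psi(y)t^{-3/2}\dd y$. The lemma follows by integration, using $e^{\theta m}=\int\theta e^{-\theta x}\1_{\{x+m>0\}}\dd x$.
\end{proof}

Let $Z\subset U$ have $n\geq2$ points. For nonempty $Y\subset Z$, let $\delta_Y=\diam(Y)$, and let $\rho_Y$ be the Euclidean distance from $Y$ to $Z\setminus Y$, with the convention $\rho_Z=4$. Call $Y$ a \emph{cluster} if $\rho_Y\geq200\,\delta_Y$. The singletons and $Z$ are clusters, and two clusters are either nested or disjoint. So the clusters form a tree, in which each cluster $P$ with $|P|\geq2$ is partitioned into $k_P\geq2$ children. There are fewer than $2n$ clusters, and $\sum k_P\leq2n$. Let $z_Y$ be the first point of $Y$ in lexicographic order. For $|Y|\geq2$ set $\tau_Y=\log(\rho_Y/(8\delta_Y))\geq3$.

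\begin{lemma}\label{geom}
If $Y$ is a child of $P$, then $\log(\delta_P/\rho_Y)\leq Ck_P$. Moreover, with $Z=\{z_1,\ldots,z_n\}$ and products taken over clusters,
$$\int_{U^n}\prod_{|Y|\geq2}e^{-2\tau_Y}\tau_Y^{-3/2}\prod_{|Y|=1}\rho_Y^{-2}\ \dd z_1\cdots\dd z_n\leq C^nn!.$$
\end{lemma}

\begin{proof}
Fix $P$, and call the points $z_Y$, for $Y$ a child of $P$, its representatives. Distances between points of two distinct children are within a factor $2$ of the distance between their representatives.

Let $Y$ be a child and let $\rho_Y/4\leq r\leq2\delta_P$. We claim that some representative lies at distance between $r/200$ and $200r$ from $z_Y$. Suppose not, and let $Y'$ be the union of the children whose representatives are within $r/200$ of $z_Y$. Some other representative is within $2\rho_Y\leq8r$ of $z_Y$, so $Y'\neq Y$. Some representative is at distance at least $\delta_P/4\geq r/8$, so $Y'\neq P$. Moreover $\delta_{Y'}\leq r/50$, and $Y'$ is at distance at least $99r$ from $P\setminus Y'$ and at least $200\,\delta_P$ from $Z\setminus P$. Thus $Y'$ is a cluster strictly between $Y$ and $P$, which is impossible.

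We now use the standard dyadic grid. Let $\mathcal T_P$ be the set of squares that contain $z_Y$, for some child $Y$, and have side in $[\rho_Y/4,2\delta_P]$. We show that $\#\mathcal T_P\leq Ck_P$, which gives the first assertion. Enumerate the representatives as $p_1,p_2,\ldots$, choosing each $p_i$ to maximize its distance $d_i$ to the preceding ones, with $d_1=\infty$. Every representative is within $\eta$ of some $p_i$ with $d_i>\eta$. Given $S\in\mathcal T_P$ of side $r$, apply this with $\eta=r/800$ to the two representatives provided by the claim. We get two distinct points $p_i$. The later one lies within $201r$ of $S$ and has $r/800<d_i\leq201r$. Each $p_i$ arises in this way from boundedly many squares, which proves the bound.

For $Y\neq Z$, let $S_Y^{\rm out}$ be the square containing $z_Y$ with side in $[\rho_Y/4,\rho_Y/2)$. For $|Y|\geq2$, let $S_Y^{\rm in}$ be the one with side in $[\delta_Y,2\delta_Y)$. The \emph{type} of $Z$ is its tree of clusters, decorated with these squares. The configurations of a given type have volume at most $n!$ times the product of the areas of the squares $S_Y^{\rm out}$ with $|Y|=1$. These areas compensate the factors $\rho_Y^{-2}$.

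It remains to sum over types. There are at most $C^n$ shapes for the tree. Given $S_P^{\rm in}$, the squares $S_Y^{\rm out}$ of the children of $P$ are nodes of at most nine quaternary trees, rooted at $S_P^{\rm in}$ and its neighbors, with at most $Ck_P$ nodes in total. This leaves $C^{k_P}$ possibilities. Given $S_Y^{\rm out}$, there are $4^j$ possibilities for $S_Y^{\rm in}$ lying $j\geq1$ generations below it, and then $e^{-2\tau_Y}\tau_Y^{-3/2}\leq C4^{-j}j^{-3/2}$. The sum over $j$ converges, and the same argument applies to $S_Z^{\rm in}$. The total is at most $C^n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{mom}]
Put $\ve=e^{-\xi L}$. For distinct points $z_1,\ldots,z_n$ of $U$, let $\mathcal E$ be the event that their mutual $D$-distances are all less than $3\ve$. We prove that
\begin{equation}\label{corr}
\E\Big[\1_{\mathcal A\cap\mathcal E}\prod_{i=1}^n\sqrt u\,e^{2u-2V_u(z_i)}\Big]\leq C^nL^2e^{-2L(n-1)}\prod_{|Y|\geq2}e^{-2\tau_Y}\tau_Y^{-3/2}\prod_{|Y|=1}\rho_Y^{-2}
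\end{equation}
for all $u$ larger than a threshold that depends only on a lower bound for $\min|z_i-z_j|$. By (M4), the condition defining $\mathcal E$ is open in $(z_1,\ldots,z_n)$. Since $\mu$ has no atoms, the proposition then follows from (C1), Fatou's lemma and Lemma \ref{geom}.

\smallskip\noindent\emph{Step 1: necks.} For a cluster $Y$, set $a_Y=\log(4/\rho_Y)$. Set $b_Y=\log(1/(2\delta_Y))$ if $|Y|\geq2$, and $b_Y=u$ if $|Y|=1$. In both cases write $\tau_Y=b_Y-a_Y$. The \emph{necks}
$$A_Y=\{z:e^{-b_Y}<|z-z_Y|<e^{-a_Y}\}$$
are disjoint, and $A_Y$ separates $Y$ from $Z\setminus Y$. Define
$$x_Y=V_{a_Y}(z_Y)-L,\qquad y_Y=V_{b_Y}(z_Y)-L,\qquad R^Y_t=V_{a_Y+t}(z_Y)-V_{a_Y}(z_Y)\quad(0\leq t\leq\tau_Y).$$
Each $R^Y$ is a Brownian motion with drift $2$. It corresponds to the Cameron--Martin functions that are radial in $A_Y$ and constant on both components of its complement. Consequently the processes $R^Y$ are independent. They are also jointly independent of the lateral parts of $h$ in all necks and of the increments $x_Y-y_{Y^+}$, where $Y^+$ is the parent of $Y$.

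For $Y\neq Z$, let $\mm_Y=\mm_{\tau_Y}(R^Y)$. Select, as a function of $R^Y$, a unit interval achieving this minimum. It corresponds to an annulus in $A_Y$ with radii $e^{-s-1}$ and $e^{-s}$. Let $W_Y$ be $e^{2\xi s}$ times the distance across this annulus for the lateral part of $h$ around $z_Y$. Given all the radial processes, $W_Y$ has a fixed law with moments of all negative orders. By (M2), the $D$-distance across the annulus is at least $\ve\,e^{-\xi(x_Y+\mm_Y)}W_Y$. Hence, on $\mathcal E$,
\begin{equation}\label{cheap}
1\leq e^{x_Y+\mm_Y}\,(3/W_Y)^{1/\xi}\qquad(Y\neq Z).
\end{equation}

\smallskip\noindent\emph{Step 2: factorization.} Put $s_Y=2$ for singletons, $s_Z=2+1/L$, and $s_Y=3$ for the other clusters. For $Y\neq Z$ put $\alpha_Y=s_{Y^+}/k_{Y^+}\leq3/2$ and $\theta_Y=s_Y-\alpha_Y>0$. Since the $\alpha_Y$ of the children of $P$ add up to $s_P$,
$$-2\sum_{|Y|=1}y_Y+\sum_{Y\neq Z}\theta_Yx_Y=-s_Zy_Z-\sum_{Y\neq Z}s_Y(y_Y-x_Y)-\sum_{Y\neq Z}\alpha_Y(x_Y-y_{Y^+}).$$
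Raise \eqref{cheap} to the power $\theta_Y$ and multiply over $Y$. On $\mathcal A\cap\mathcal E$, we find that $\prod_ie^{-2V_u(z_i)}$ is at most
\begin{equation}\label{fact}
Ce^{-2L(n-1)}\ \1_{\{\min R^Z>-\beta\}}e^{-s_ZR^Z_{\tau_Z}}\prod_{Y\neq Z}e^{\theta_Y\mm_Y-s_YR^Y_{\tau_Y}}\ \times\ e^{G}\prod_{Y\neq Z}(3/W_Y)^{\theta_Y/\xi},
\end{equation}
where
$$G=\sum_{Y\neq Z}\alpha_Y\big(h_{\rho_Y/4}(z_Y)-h_{2\delta_{Y^+}}(z_{Y^+})\big).$$
We used $|V_0(z_Z)|\leq\beta$ and $a_Y\geq b_{Y^+}$.

\smallskip\noindent\emph{Step 3: the nonradial factor.} We show that $\Var(G)\leq Cn$. For $|P|\geq2$, decompose $h$ in $\D(z_P,2\delta_P)$ as a zero-boundary GFF plus a harmonic function. The terms of $G$ coming from the children of $P$ split accordingly as $G_P'+G_P''$. The variables $G_P'$ are uncorrelated, because $G'_P$ is independent of the field outside that disc, which determines $G'_{P'}$ whenever $P'\not\subset P$. By Lemma \ref{geom},
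$$\Var(G_P')\leq9\max_{Y^+=P}\log(8\delta_P/\rho_Y)\leq Ck_P.$$
The variable $G_P''$ is a combination of increments of the harmonic part within the disc of half the radius. It has bounded variance, and it is a linear function of the field in $A_P$ modulo constants. Lemma \ref{BL} gives $\Var(\sum G_P'')\leq Cn$, and the bound on $\Var(G)$ follows.

By the Cauchy--Schwarz inequality and Lemma \ref{BL}, the part of \eqref{fact} after the multiplication sign has conditional expectation at most $C^n$, given the radial processes.

\smallskip\noindent\emph{Step 4: the radial factors.} By Girsanov's theorem, $\E[F(R^Y)]=e^{-2\tau_Y}\E[F(W)e^{2W_{\tau_Y}}]$ for a standard Brownian motion $W$. We apply Lemma \ref{ballot}. The cluster $Z$ contributes at most $CL^2e^{-2\tau_Z}\tau_Z^{-3/2}$. Every other cluster with $|Y|\geq2$ contributes at most $Ce^{-2\tau_Y}\tau_Y^{-3/2}$. A singleton contributes at most $Ce^{-2(u-a_Y)}(u-a_Y)^{-1/2}$, and after multiplication by $\sqrt u\,e^{2u}$ this is at most $C\rho_Y^{-2}$ for large $u$. This proves \eqref{corr}.
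\end{proof}

\begin{proposition}\label{low}
Almost surely on $\mathcal A$, we have $m^\varphi\geq c\,\mu$ on $U$.
\end{proposition}

\begin{proof}
Proposition \ref{mom} gives $\M\big(\mu(B(x,e^{-\xi L})\cap U)>se^{-2L}\big)\leq CL^2e^{-cs}$ for $s\geq1$. Take $s=(4/c)\log L$ and sum over integers $L$. By the Borel--Cantelli lemma, $\limsup_{\ve\to0}\mu(B(x,\ve))/\varphi(\ve)\leq C$ holds $\M$-a.e. Now apply Lemma \ref{dens}.
\end{proof}

\section{Bounding the Hausdorff measure from above}\label{sec:up}

We keep the notation $U,\beta,\mathcal A,\M$. This section proves the reverse comparison.

\begin{proposition}\label{up}
Almost surely on $\mathcal A$, we have $m^\varphi\leq C\mu$ on $U$.
\end{proposition}

We start by describing the surface near a $\mu$-typical point. Let $h^\circ$ be the lateral part of $h$ around $0$. Let $D^\circ$ and $\mu^\circ$ be the metric and the measure on $\C\setminus\{0\}$ associated with $h^\circ+2\log(1/|\cdot|)$. Their joint law is invariant under dilations.

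Under a probability measure $\Q$, let $(V_t)_{t\geq0}$ be independent of $h^\circ$ and such that $\beta+V$ is a three-dimensional Bessel process started at $\beta$. On the punctured unit disc, multiply the length element of $D^\circ$ by $e^{-\xi V_t}$ and the measure $\mu^\circ$ by $e^{-2V_t}$ on the circle $|z|=e^{-t}$. Let $\omega$ denote the resulting pair (lengths of paths, measure). For $x\in U$, let $\omega(x)$ be the corresponding pair obtained from $(D,\mu)$ by translating $x$ to $0$ and subtracting $h_1(x)$ from the field. The appearance of a Bessel process in the next lemma is classical for critical chaos \cite{DRSV1}.

\begin{lemma}\label{root}
The image of $\M$ under $(h,x)\mapsto\omega(x)$ is at most $C$ times the law of $\omega$ under $\Q$.
\end{lemma}

\begin{proof}
Fix $t>0$ and let $A=\{e^{-t}<|z|<1\}$. The restriction of $\omega$ to $A$ is determined by countably many observables: the masses of continuous test functions supported in $A$, and the quantities $\min(D(y,y'),D(y,\partial A))$ for rational $y,y'\in A$. For $\omega(x)$, these are continuous in $x$. Let $F\geq0$ be a bounded continuous function of finitely many of them. By (C1), Fatou's lemma and translation invariance,
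$$\M[F(\omega(x))]\leq C\liminf_{u\to\infty}\sqrt u\ \E\Big[e^{2u-2V_u(0)}\1_{\{\min_{s\leq u}V_s(0)>-\beta\}}F(\omega(0))\Big].$$
The exponential factor turns $V(0)$ into a standard Brownian motion and does not affect $h^\circ$. Given its past up to time $t$, this Brownian motion stays above $-\beta$ during $[t,u]$ with probability at most $(\beta+V_t(0))/\sqrt{u-t}$. Weighting by $(\beta+V_t(0))/\beta$, on the event that $-\beta$ has not been reached, produces the Bessel process. Hence $\M[F(\omega(x))]\leq C\,\Q[F(\omega)]$, and the lemma follows.
\end{proof}

Under $\Q$, we write $\mathcal V(\ve)$ for the mass of the set of points joined to $0$ by a path of length at most $\ve$. For integers $L\geq1$, let $\lambda_L$ be the last time at which $V=L$. By Williams' decomposition \cite{RY}, $V_{\lambda_L+\cdot}-L$ is a three-dimensional Bessel process started at $0$, independent of the past. The pieces of $V$ between consecutive times $\lambda_L$ are thus i.i.d.\ after recentering. Their durations $\sigma_L=\lambda_{L+1}-\lambda_L$ satisfy $\Q(\sigma_L>t)\leq Ct^{-1/2}$. We put $j_L=\lceil\lambda_L\rceil+1$.

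For $i\in\Z$, let $O_i=\{e^{-i-2}<|z|<e^{-i+1}\}$. An \emph{$i$-circuit} is a circuit of the annulus with center $e^{-i}$ and radii $0.6e^{-i}$ and $0.7e^{-i}$. It lies in $O_i$ and in the right half-plane, and it meets every $(i+1)$-circuit. Let $\ell_i$ be twice the infimal $D^\circ$-length of an $i$-circuit. The $\ell_i$ are identically distributed and have all moments.

\begin{lemma}\label{neg}
For every $\ve\in(0,1]$, $\Q[\mathcal V(\ve)^{-4}]\leq C\ve^{-4d}$.
\end{lemma}

\begin{proof}
We may take $\ve=e^{-\xi L}$ with $L\geq1$ an integer. For $k\geq1$, write $j=j_{L+k}$ and $V^k=V_{\lambda_{L+k}+\cdot}-(L+k)$, and set
$$\Sigma_k=\sum_{i\geq j}\ell_i\exp\Big(-\xi\min_{[i-1,i+2]}(V-L-k)\Big).$$
For a three-dimensional Bessel process, the number of unit time intervals during which it visits $[0,a]$ has $L^q$-norm at most $C_q(1+a)^2$. Hence $\Sigma_k$ has all moments, uniformly in $k$ and $L$.

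Say that $i$ is $K$-regular if the closed disc with center $e^{-i}$ and radius $0.7e^{-i}$ has $\mu^\circ$-mass at least $1/K$ and $D^\circ$-diameter at most $K$, for paths in $O_i$. By (M4) and (C1), this has probability close to $1$ when $K$ is large. Let $F_k$ be the event that $\Sigma_k+K\leq e^{\xi k}$ and one of $j,j+3,\ldots,j+3k$ is $K$-regular. By Lemma \ref{BL}, for every $A>0$ we can choose $K$ so that $\Q(F_k^c)\leq C_Ae^{-Ak}$ for all $k$.

On $F_k$, the circuits join the regular disc to $0$, and so
$$\mathcal V(\ve)\geq K^{-1}\exp\Big(-2L-2k-2\max_{[0,3k+4]}V^k\Big).$$
We have $\Q[\exp(16\max_{[0,3k+4]}V^k)]\leq e^{Ck}$, with $C$ independent of $A$. Decompose according to the first $k$ such that $F_k$ holds, and use the Cauchy--Schwarz inequality. For large $A$, this gives $\Q[\mathcal V(\ve)^{-4}]\leq Ce^{8L}=C\ve^{-4d}$.
\end{proof}

The next lemma shows that a ball of bounded radius can have mass of order $s$ at a cost $e^{-Cs}$.

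\begin{lemma}\label{gadget}
There are constants $c_0,C_0$ such that, for every $N=2^n\geq16$, the following event $E(N)$ has probability at least $e^{-C_0N^2}$. For every $i\geq0$ there is an $i$-circuit of $D^\circ$-length at most $C_0(1+i)$, and the points joined to the chosen $0$-circuit by a path in $O_0$ of $D^\circ$-length at most $C_0$ have $\mu^\circ$-mass at least $c_0N^2$.
\end{lemma}

\begin{proof}
Put $r=1/(10N)$ and $z_v=1+rv$ for $v\in\Z^2\subset\C$. Consider the block $\{0,\ldots,N\}^2$ and the tail $\{(i,0):N<i\leq8N\}$. For $v$ in their union, choose a circuit $\gamma_v$ of the annulus with center $z_v$ and radii $0.6r$ and $0.7r$, of $D^\circ$-length at most twice the infimum. Denote twice this infimum by $l_v$. The circuits of neighboring vertices intersect. Let $\nu(v)$ be the largest $k\leq n$ such that $2^k$ divides a coordinate of $v$. Define
$$u_v=\big\lfloor-\xi^{-1}\log(4^{\nu(v)}l_v)\big\rfloor$$
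on the block. On the tail, take the minimum of this quantity and $0$, and set $u_v=0$ elsewhere. Let $(\chi_v)$ be a smooth partition of unity, obtained by translating and rescaling a fixed function, with $\chi_v$ supported in $\D(z_v,r)$. Put
$$g=\sum_v\chi_v\min_{|w-v|\leq2}u_w.$$
Then $\min_{|w-v|\leq4}u_w\leq g\leq u_v$ on $\D(z_v,r)$.

The Dirichlet energy of $g$ is at most $C\,\mathcal I(u)$, where $\mathcal I(u)=\sum_{v\sim w}(u_v-u_w)^2$. For neighbors $v,w$ in the block, $\E[(\log l_v-\log l_w)^2]\leq C$ by scaling, and the sum of $\nu(v)^2$ over the block is $O(N^2)$. There are $O(N)$ other nonzero terms, each with expectation $O(n^2)$. Hence $\E[\mathcal I(u)]\leq CN^2$.

Now add the odd function $\hat g(z)=g(z)-g(-z)$ to $h^\circ$. It equals $g$ in the right half-plane, and it belongs to the Cameron--Martin space of $h^\circ$. We examine the modified geometry.

The circuit $\gamma_v$ now has length at most $4^{-\nu(v)}$. From a vertex of the block whose coordinates are both divisible by $2^k$, one reaches a vertex whose coordinates are both divisible by $2^{k+1}$ in at most $2^{k+1}$ steps, through vertices with $\nu\geq k$. From a corner, one reaches the end of the tail in at most $9N$ steps, through vertices with $\nu=n$. So the union of all the $\gamma_v$ has bounded diameter, for paths inside it. This union crosses every $0$-circuit. Since $g\leq0$ outside the $3r$-neighborhood of the square $[1,1.1]\times[0,0.1]$, no $i$-circuit with $i\geq0$ has become longer.

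Consider next the $N^2/256$ vertices $v$ of the block whose coordinates are both equal to $8$ modulo $16$. Call such a vertex $K$-regular if, before the modification:
\begin{itemize}
\item $l_w\leq Kl_v$ whenever $|w-v|\leq4$;
\item the closure of $\D(z_v,0.7r)$ has $\mu^\circ$-mass at least $l_v^d/K$, and $D^\circ$-diameter at most $Kl_v$ for paths in $\D(z_v,r)$.
\end{itemize}
By scaling, this has probability at least $0.9$ for a suitable $K$ independent of $v$ and $N$. For a regular vertex, $|\xi g+\log l_v|\leq C$ on $\D(z_v,r)$. After the modification, its disc therefore has diameter at most $C$ and mass at least $c$.

With probability at least $1/2$, three things occur together: half of these vertices are regular, $\mathcal I(u)\leq CN^2$, and $\ell_i\leq C(1+i)$ for all $i\geq0$. In that case $h^\circ+\hat g\in E(N)$. There are at most $e^{CN^2}$ integer arrays $u$ supported on the block and the tail with $\mathcal I(u)\leq CN^2$, as one sees by recording increments along a spanning tree. So there is a \emph{deterministic} $\hat g$, with Cameron--Martin norm $\|\hat g\|\leq CN$, such that $\P(h^\circ+\hat g\in E(N))\geq e^{-CN^2}$. Finally, the Cameron--Martin formula and the Cauchy--Schwarz inequality give
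$$\P(E(N))\geq e^{-\|\hat g\|^2}\,\P(h^\circ+\hat g\in E(N))^2.\qedhere$$
\end{proof}

\begin{lemma}\label{heavy}
For all large $n$, with $\Q$-probability at least $1-C/n$, there is an integer $L\in[n,2n]$ such that $\mathcal V(Ce^{-\xi L})\geq c\,e^{-2L}\log n$.
\end{lemma}

\begin{proof}
Call a level $L$ \emph{good} if $\sigma_L\geq5$, if $V\leq L+2$ on $[\lambda_L,\lambda_{L+1}]$, and if $\sigma_{L+k}\leq10e^{\xi k/4}$ for every $k\geq0$. This event has a fixed positive probability. Up to an event of probability $Ce^{-ck}$, it depends only on $k$ consecutive pieces of $V$. By Chebyshev's inequality, there are at least $cn$ good levels in $[n,2n]$, except with probability $C/n$. The corresponding integers $j_L$ are distinct. We can thus select, as a function of $V$, a set $\mathcal L$ of $\lceil\sqrt n\,\rceil$ good levels whose $j_L$ differ by more than $n^{1/4}+3$.

Let $N$ be the largest power of $2$ such that $C_0N^2\leq\frac14\log n$. For $L\in\mathcal L$, let $E_L$ be the event $E(N)$ rescaled by $e^{-j_L}$, where we retain only the conditions on the circuits with $j_L\leq i\leq j_L+n^{1/4}$ and the condition on the mass. Given $V$, each $E_L$ has probability at least $n^{-1/4}$, and these events depend on $h^\circ$ in disjoint annuli. By Lemma \ref{BL}, they all fail with probability at most $(1-n^{-1/4})^{\sqrt n/4}$. In addition, except with probability $C/n$, we have $\ell_i\leq C_0(1+i-j_L)$ for all $L\in\mathcal L$ and $i>j_L+n^{1/4}$.

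Suppose that the latter bound holds, and that $E_L$ occurs for some $L\in\mathcal L$. Consider the indices $i\geq j_L$ such that $i-1\in[\lambda_{L+k},\lambda_{L+k+1})$. There are at most $Ce^{\xi k/4}$ of them. Each has an $i$-circuit of $D^\circ$-length at most $Ce^{\xi k/4}$, on which $V\geq L+k$. The circuits with $i\geq j_L$ therefore have total length at most $Ce^{-\xi L}\sum_ke^{-\xi k/2}$. Since $L\leq V\leq L+2$ on $O_{j_L}$, the set provided by $E_L$ lies within distance $Ce^{-\xi L}$ of $0$, and it has mass at least $c_0N^2e^{-2L-4}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{up}]
Put $\ve_n=e^{-2\xi n}$. For a constant $c_1>0$, let $H_n$ be the set of all $y\in U$ such that $\mu(B(y,\ve))<c_1\varphi(\ve)$ for every $\ve\in[\ve_n,\ve_n^{1/4}]$. By Lemmas \ref{root}, \ref{neg} and \ref{heavy}, if $c_1$ is small enough,
\begin{equation}\label{up1}
\M(x\in H_n)\leq C/n,\qquad\M[\mu(B(x,\ve))^{-4}]\leq C\ve^{-4d}.
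\end{equation}
We argue on $\mathcal A$. By the second bound, $\mu$-a.e.\ $x\in U$ satisfies $\mu(B(x,\ve))\geq\ve^{d+1}$ for all small $\ve$. Call these points typical. They are dense in $U$.

We first bound covering numbers by integrals. Put $q=2d+1$ and
$$\Psi_\ve(y)=\ve^{-d}+\sum_{k\geq1}\frac{2^{-qk}\,\ve^d}{\mu(B(y,2^{-k}\ve))^2}.$$
By \eqref{up1}, the norm of $\Psi_\ve$ in $L^2(\M)$ is at most $C\ve^{-d}$. We claim that every typical $x$ satisfies
\begin{equation}\label{up2}
\int_{B(x,\ve)}\Psi_\ve\,\dd\mu\geq4^{-q}.
\end{equation}
Write $v_k=\mu(B(x,2^{-k}\ve))$. The claim is clear if $v_0\geq\ve^d$. Otherwise, let $k\geq1$ be the first index with $v_k\geq2^{-q}v_{k-1}$, which exists because $x$ is typical. Then $v_{k-1}\leq2^{-q(k-1)}\ve^d$. For $y\in B(x,2^{-k}\ve)$ we have $\mu(B(y,2^{-k}\ve))\leq v_{k-1}$. The integral is thus at least $2^{-qk}\ve^dv_k/v_{k-1}^2\geq4^{-q}$.

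Fix a compact set $U_0\subset U$, a small $\eta>0$, and $c_2=c_13^{-d-1}$. Let $\mathcal B$ be the set of all $x\in U_0$ such that $\mu(B(x,\ve))\leq c_2\varphi(\ve)$ for every $\ve\leq\eta$. For large $n$, every point within $D$-distance $2\ve_n$ of $\mathcal B$ belongs to $H_n$. Among the typical points within distance $\ve_n$ of $\mathcal B$, take a maximal family with mutual distances greater than $2\ve_n$. The balls of radius $3\ve_n$ around these points cover $\mathcal B$. The balls of radius $\ve_n$ are disjoint and contained in $H_n$. By \eqref{up2},
$$m^\varphi(\mathcal B)\leq4^q\liminf_{n\to\infty}\varphi(6\ve_n)\int_{H_n}\Psi_{\ve_n}\,\dd\mu .$$
By \eqref{up1} and the Cauchy--Schwarz inequality, the expectation on $\mathcal A$ of the quantity under the liminf is $O(n^{-1/2}\log n)$. So $m^\varphi(\mathcal B)=0$ by Fatou's lemma.

Letting $\eta\downarrow0$ and $U_0\uparrow U$, we find that $\limsup_{\ve\to0}\mu(B(x,\ve))/\varphi(\ve)\geq c_2$ for $m^\varphi$-a.e.\ $x\in U$. Lemma \ref{dens} completes the proof.
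\end{proof}

\section{Identification of the Hausdorff measure}\label{sec:01}

\begin{proof}[Proof of Theorem \ref{haus}]
By Propositions \ref{low} and \ref{up}, on $\mathcal A$ the measure $m^\varphi$ has a density with respect to $\mu$ on $U$, with values in $[c,C]$. By the Besicovitch differentiation theorem, this density is given $\mu$-a.e.\ by
$$g(x)=\limsup_{k\to\infty}\frac{m^\varphi(\D(x,e^{-k})\setminus\{x\})}{\mu(\D(x,e^{-k})\setminus\{x\})}.$$
The Hausdorff measure of an open set depends only on the lengths of paths in that set. Adding a constant $a$ to the field multiplies both $m^\varphi$ and $\mu$ by $e^{2a}$, because $\xi d=2$. Hence $g(x)=\Phi(\omega(x))$, where $\Phi$ is a measurable function that depends only on the restriction of its argument to an arbitrarily small punctured disc.

Under $\Q$, for every $k$, the variable $\Phi(\omega)$ is thus a function of $(V_t)_{t\geq k}$ and of the restriction of $h^\circ$ to $\D(0,e^{-k})$. The Bessel process has a trivial tail $\sigma$-field, $h^\circ$ has a trivial germ $\sigma$-field at $0$, and the two are independent. So $\Phi(\omega)$ is $\Q$-a.s.\ equal to a constant $\kappa(\beta)$, which does not depend on $U$.

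By Lemma \ref{root}, $m^\varphi=\kappa(\beta)\mu$ on $U$, a.s.\ on $\mathcal A$. In particular $0<\kappa(\beta)<\infty$ as soon as $\P(\mathcal A)>0$. The events $\mathcal A$ increase with $\beta$, and their probability tends to $1$. Therefore $\kappa(\beta)$ equals a fixed constant $\kappa$ for large $\beta$, and $m^\varphi=\kappa\mu$ on $U$ almost surely. Covering $\C$ by countably many discs $U$ finishes the proof.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AFS} M. Ang, H. Falconet, X. Sun, Volume of metric balls in Liouville quantum gravity. Electron. J. Probab. 25 (2020).
\bibitem{AIM} K. Astala, T. Iwaniec, G. Martin, \emph{Elliptic Partial Differential Equations and Quasiconformal Mappings in the Plane}. Princeton University Press, 2009.
\bibitem{BGS} M. Bhatia, E. Gwynne, J. Sung, Area measures and branched polymers in supercritical Liouville quantum gravity. Preprint (2024).
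\bibitem{Can} J. W. Cannon, The combinatorial Riemann mapping theorem. Acta Math. 173 (1994).
\bibitem{CDP} W.-K. Chen, N. Dafnis, G. Paouris, Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. Adv. Math. 280 (2015).
\bibitem{DDDF} J. Ding, J. Dub\'edat, A. Dunlap, H. Falconet, Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. Publ. Math. IH\'ES 132 (2020).
\bibitem{DG1} J. Ding, E. Gwynne, Tightness of supercritical Liouville first passage percolation. J. Eur. Math. Soc. 25 (2023).
\bibitem{DG2} J. Ding, E. Gwynne, Uniqueness of the critical and supercritical Liouville quantum gravity metrics. Proc. London Math. Soc. 126 (2023).
\bibitem{DG3} J. Ding, E. Gwynne, The critical Liouville quantum gravity metric induces the Euclidean topology. Front. Math. 19 (2024).
\bibitem{DRSV1} B. Duplantier, R. Rhodes, S. Sheffield, V. Vargas, Critical Gaussian multiplicative chaos: convergence of the derivative martingale. Ann. Probab. 42 (2014).
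\bibitem{DRSV2} B. Duplantier, R. Rhodes, S. Sheffield, V. Vargas, Renormalization of critical Gaussian multiplicative chaos and KPZ relation. Comm. Math. Phys. 330 (2014).
\bibitem{GRS} F. Guerra, L. Rosen, B. Simon, The $P(\phi)_2$ Euclidean quantum field theory as classical statistical mechanics. Ann. of Math. 101 (1975).
\bibitem{GM} E. Gwynne, J. Miller, Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. Invent. Math. 223 (2021).
\bibitem{GMS} E. Gwynne, J. Miller, S. Sheffield, The Tutte embedding of the Poisson--Voronoi tessellation of the Brownian disk converges to $\sqrt{8/3}$-Liouville quantum gravity. Comm. Math. Phys. 374 (2020).
\bibitem{GS} E. Gwynne, J. Sung, The Minkowski content measure for the Liouville quantum gravity metric. Ann. Probab. 52 (2024).
\bibitem{HRV} Y. Huang, R. Rhodes, V. Vargas, Liouville quantum gravity on the unit disk. Ann. Inst. H. Poincar\'e Probab. Statist. 54 (2018).
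\bibitem{Kav} K. Kavvadias, Convergence of the subcritical $\gamma$-LQG metric to the critical $2$-LQG metric as $\gamma\to2$. arXiv:2608.29361.
\bibitem{LG} J.-F. Le Gall, The volume measure of the Brownian sphere is a Hausdorff measure. Electron. J. Probab. 27 (2022). arXiv:2105.05615.
\bibitem{MS} J. Miller, S. Sheffield, Liouville quantum gravity and the Brownian map III: the conformal structure is determined. Probab. Theory Related Fields 179 (2021).
\bibitem{MT} J. Miller, Y. Tian, Quasisymmetric rigidity of the Brownian sphere. arXiv:2606.10973.
\bibitem{OAI} OpenAI, The critical Liouville quantum sphere and geometric limits of FK maps at $q=4$. Preprint (2026), github.com/openai/math.
\bibitem{Pfe} J. Pfeffer, Weak Liouville quantum gravity metrics with matter central charge $\mathbf c\in(-\infty,25)$. Probab. Math. Phys. 5 (2024).
\bibitem{Pow1} E. Powell, Critical Gaussian chaos: convergence and uniqueness in the derivative normalisation. Electron. J. Probab. 23 (2018).
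\bibitem{Pow2} E. Powell, Critical Gaussian multiplicative chaos: a review. Markov Process. Related Fields 27 (2021).
\bibitem{RY} D. Revuz, M. Yor, \emph{Continuous Martingales and Brownian Motion}, 3rd ed. Springer, 1999.
\end{thebibliography}

\end{document}
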